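\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{assump}{Assumption}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Glue}{Glue}
\DeclareMathOperator{\diam}{diam}
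\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\bf Stationary metrics for multidimensional multiplicative cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first passage percolation in a Mandelbrot cascade on the cube $[0,1]^N$, $N\geq2$. For a class of weights containing the log-normal ones, and throughout the subcritical phase, we prove that the renormalized distances converge in probability to a random geodesic metric inducing the Euclidean topology. The limit is stationary: gluing $2^N$ independent, randomly dilated copies of it gives back its law. Under a moment condition, this property characterizes it up to a constant factor. Such metrics had been constructed on the interval and on hierarchical graphs, and the case of the square was left open. We regard a stationary metric as a travelling front, and begin the proof of tightness by capturing the iteration at suitable moments, in the spirit of the work of Giletti and Rossi on multistable reaction-diffusion equations.
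\end{abstract}

\section{Introduction}\label{sec:intro}

This paper deals with the random geometry that a multiplicative cascade induces on the cube $I=[0,1]^N$, where $N\geq2$. Let $\cQ_k$ be the set of closed dyadic subcubes of $I$ of side $2^{-k}$; we call $k$ their \emph{level}. We attach to the cubes of positive level independent copies $W_Q$ of a positive random variable $W$, and we set
$$w(Q):=\prod_{Q\subseteq P\subsetneq I}W_P .$$
Given a family $\cC$ of cubes of the same level and a metric $d_Q$ on each of them, their \emph{gluing} is
$$\Glue(d_Q:Q\in\cC)(x,y):=\inf\sum_{i=1}^l d_{Q_i}(x_{i-1},x_i),$$
where the infimum runs over finite sequences with $x_0=x$, $x_l=y$ and $x_{i-1},x_i\in Q_i\in\cC$. We fix a norm $\|\cdot\|$ on $\R^N$ and consider the random metrics
\begin{equation}\label{eq:Dn}
D_n:=\Glue\big(2^n w(Q)\,\|\cdot-\cdot\|\ :\ Q\in\cQ_n\big).
\end{equation}
For the Euclidean norm, $D_n$ is the piecewise flat metric in which each $Q\in\cQ_n$ has side $w(Q)$. The problem is to decide whether $D_n$, once renormalized, converges to a nondegenerate metric.

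We make two hypotheses. The first one holds for log-normal weights.

\begin{assump}[Weights]\label{ass:W}
One has $\E W^s<\infty$ for all $s\in\R$. The variable $\log W$ has a continuous and positive density on $\R$, and it satisfies a Poincar\'e inequality: there is $C$ such that $\Var f(\log W)\leq C\,\E f'(\log W)^2$ for all Lipschitz functions $f$.
\end{assump}

The Poincar\'e inequality is automatic if the density is log-concave \cite{Bob}. The second hypothesis involves the growth rate of distances. Two cubes \emph{touch} if they intersect. A \emph{chain} from $x$ to $y$ is a finite sequence of cubes, each touching the next, the first containing $x$ and the last containing $y$. Let $\Lambda_n(x,y)$ be the minimum of $\sum_i w(Q_i)$ over the chains of level $n$ from $x$ to $y$, and put
$$a_n:=\max_{x,y\in I}\E\Lambda_n(x,y),\qquad \lambda:=\lim_{n\to\infty}a_n^{-1/n}\in(0,\infty).$$
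The existence of the limit is checked in Section~\ref{sec:speed}.

\begin{assump}[Subcritical phase]\label{ass:sub}
There is $q>1$ such that $2^N\,\E(\lambda W)^q<1$.
\end{assump}

This makes the heaviest cube of level $n$ negligible with respect to macroscopic distances. Proposition~\ref{prop:lognormal} shows that such a condition cannot be avoided.

\paragraph{The notion of stationary metric}
Let $\cM$ be the set of metrics on $I$ which are continuous on $I\times I$, with the uniform topology. By compactness, they all induce the Euclidean topology. Metrics on a dyadic cube are identified with metrics on $I$ through the natural homothety.

\begin{defi}\label{def:stat}
A random element $D$ of $\cM$ is a \emph{stationary metric} with factor $\lambda'>0$ if
$$\Glue(\lambda'W_P D^P:P\in\cQ_1)$$
has the law of $D$, where the $D^P$ are independent copies of $D$, independent of $(W_P)_{P\in\cQ_1}$.
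\end{defi}

Let us review what is known. On the interval, distances are masses of the cascade measure of Kahane and Peyri\`ere \cite{KP}, and the resulting geometry was studied by Benjamini and Schramm \cite{BS}. In higher dimension the optimal path depends on $n$, and the martingale structure is lost. Khristoforov, Kleptsyn and Triestino \cite[Section 1.1]{KKT} formulate the problem of the limit and of the stationary metric on the square. (They also put a weight on $I$ itself, which only multiplies the limit by an independent copy of $W$.) Following a question of Benjamini, they solve the analogous problem on hierarchical graphs. There the pieces are glued at finitely many points, so that the fixed point equation reduces to finitely many distances. On the square, Ding and Goswami \cite{DGo} bounded the growth exponent for log-normal weights of small variance. To our knowledge, neither tightness nor the existence of a stationary metric has been established for a log-normal cascade with $N\geq2$.

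The problem is a hierarchical counterpart of the construction of the Liouville quantum gravity metric. For the planar Gaussian free field, tightness is due to Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF}, and convergence to Gwynne and Miller \cite{GM}. Ding, Gwynne and Zhuang \cite{DGZ} proved tightness for log-correlated Gaussian fields in every dimension. These results concern fields which are invariant under translations and rotations, and they do not cover cascades. In a cascade, two touching cubes of level $n$ may have independent weights $w$, so that their ratio is out of control, and paths can exploit this by running along the dyadic hyperplanes.

\paragraph{Main results}
We write $\mathbf e:=(1,\dots,1)$ and $m_n:=\E D_n(0,\mathbf e)$.

\begin{theo}[Convergence]\label{th:conv}
Under Assumptions~\ref{ass:W} and~\ref{ass:sub}, the metrics $D_n/m_n$ converge in probability, uniformly on $I\times I$, to a random geodesic metric $D\in\cM$ which does not depend on the norm in~\eqref{eq:Dn}.

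Moreover, $m_n/m_{n+1}\to\lambda$, $\E(\diam D)^q<\infty$, and $D$ is stationary with factor $\lambda$.
\end{theo}

\begin{theo}[Uniqueness]\label{th:uniq}
Under the same assumptions, let $D'$ be a stationary metric with factor $\lambda'$ such that $\E(\diam D')^q<\infty$. Then $\lambda'=\lambda$, and $D'$ has the law of $cD$ for some constant $c>0$.
\end{theo}

Randomness is essential here: if $W\equiv1$, then every norm gives a stationary metric. Our last statement says that, for log-normal weights, Theorem~\ref{th:conv} is sharp except possibly in the critical case.

\begin{prop}\label{prop:lognormal}
Let $\log W$ be a centred Gaussian variable of variance $\sigma^2>0$, and let $v:=\sigma\sqrt{2N\log2}$.
\begin{enumerate}[$(i)$]
\item If $\sigma^2<2N\log 2$ and $\log\lambda+v<0$, then Assumptions~\ref{ass:W} and~\ref{ass:sub} hold. This is the case whenever $\sigma^2<(\log2)/(8N)$.
\item If $\sigma^2\geq2N\log2$ or $\log\lambda+v>0$, then no renormalized subsequence of $(D_n)$ converges in law to a random element of $\cM$.
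\end{enumerate}
\end{prop}

\begin{rmk}
The same threshold appears on hierarchical graphs \cite{KKT}. We do not treat the critical case, and we do not claim that $\lambda^nm_n$ converges.
\end{rmk}

\paragraph{Plan of the paper}
The capture step in our proof of tightness is in the spirit of the construction of pulsating fronts by Giletti and Rossi~\cite{GR}, which builds on Weinberger's recursion \cite{W02}. Gluing preserves the order and commutes with dilations, that is, with translations in logarithmic scale. A stationary metric is thus a travelling front of speed $-\log\lambda$. The danger is that the iteration splits into a terrace, with diameters running ahead of crossing distances. In \cite{GR}, the speed is first defined from the top state alone. The iteration is then observed in a slightly slower frame and captured at moments when its motion is under control. This produces the uppermost front, and the state below it is identified afterwards. Our first two steps are loosely analogous:
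\begin{enumerate}
\item The recursion and its speed (Section~\ref{sec:scheme}).
\item Capture of the sequence and exclusion of intermediate states (Section~\ref{sec:capture}).
\end{enumerate}
This gives tightness. Unlike in \cite{GR}, the captured sequence is not monotone and the evolution operator is not continuous. The passage to a fixed point therefore takes further steps:
\begin{enumerate}
\setcounter{enumi}{2}
\item Comparison of two solutions up to a constant (Section~\ref{sec:compare}).
\item Rerouting of geodesics, which replaces the strong maximum principle (Section~\ref{sec:reroute}).
\item Passage to the limit and sliding argument (Section~\ref{sec:limit}).
\end{enumerate}
Section~\ref{sec:lognormal} contains the proof of Proposition~\ref{prop:lognormal}, and the Appendix lists the classical results that we use.

Several tools come from first passage percolation. Submultiplicativity is an argument of Curien reported in \cite{KKT}. Chaining and variance bounds along geodesics are used in \cite{DD,DDDF}, and a zero-one law for nondegeneracy, proved differently, in \cite{DGZ}. Improving an optimal bi-Lipschitz constant by forcing geodesics through shortcuts is the strategy of \cite{GM,DGw}; see \cite{ABK} for a recent use of optimal constants for diffusions. The measurability argument follows \cite{GMloc}, and our counting of modifications is in the spirit of van den Berg and Kesten \cite{BK}. What is specific to cascades is the treatment of the unbounded contrast between neighbouring cubes, and the proof that gluing survives in the limit.

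\section{The recursion}\label{sec:scheme}

Throughout, $|\cdot|$ is the supremum norm. It is used for $\dist$ and for the diameter of a path, whereas the length of a path always refers to a random metric. We often use the following fact: \emph{two dyadic cubes of level at most $k$ at distance less than $2^{-k}$ touch}. The $\sigma$-field generated by the weights of level at most $k$ is denoted by $\cF_k$. We write $D_n^Q$, $\Lambda_n^Q$ for the copies of $D_n$, $\Lambda_n$ built on $Q$ from the weights strictly below $Q$.

\subsection{Defining the speed}\label{sec:speed}

Choose, in an $\cF_k$-measurable way, an optimal chain $Q_1,\dots,Q_l$ for $\Lambda_k(x,y)$ and points $x_i\in Q_i\cap Q_{i+1}$, with $x_0=x$, $x_l=y$. The cubes are distinct and
\begin{equation}\label{eq:sub}
\Lambda_{k+n}(x,y)\leq\sum_i w(Q_i)\Lambda_n^{Q_i}(x_{i-1},x_i),
\end{equation}
where the terms are independent given $\cF_k$. Hence $a_{k+n}\leq a_ka_n$. Since $a_n\geq\E\Lambda_n(0,0)=(\E W)^n$, Fekete's lemma shows that $\lambda$ is well defined and that $a_n\geq\lambda^{-n}$.

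\emph{Until the end of Section~\ref{sec:limit} we replace $W$ with $\lambda W$.} Thus $\lambda=1$ and
$$1\leq a_n=e^{o(n)}.$$
Define $\beta>0$ by $2^N\E W^q=e^{-4\beta q}$. Then $\E W<1$. Bounding a maximum by a sum, we also get
\begin{equation}\label{eq:max}
\Big\|\max_{Q\in\cQ_k}w(Q)X_Q\Big\|_q\leq e^{-4\beta k}\max_{Q\in\cQ_k}\|X_Q\|_q
\end{equation}
whenever the variables $X_Q\geq0$ are independent of $\cF_k$.

\begin{lem}\label{lem:moment}
Let $b_n:=\max_{x,y}\|\Lambda_n(x,y)\|_q$. There is $C$ such that, for all $n$,
$$b_n+\|\diam D_n\|_q\leq C\sum_{j=0}^ne^{-3\beta j}a_{n-j}.$$
\end{lem}

\begin{proof}
Rosenthal's inequality, applied to \eqref{eq:sub} given $\cF_k$, yields
$$b_{k+n}\leq C_q\big(b_ka_n+e^{-4\beta k}b_n\big).$$
Fix $k$ with $C_q\leq e^{\beta k}$ and iterate: this is the bound on $b_n$.

Next, $D_n\leq C\Lambda_n$. Given $x$, take nested cubes $Q_j\in\cQ_j$ containing $x$, with lowest corners $o_j$. Then
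$$D_n(0,x)\leq C\sum_{j<n}w(Q_j)\Lambda^{Q_j}_{n-j}(o_j,o_{j+1})+Cw(Q_n).$$
Given $Q_j$, there are $2^N$ possibilities for $o_{j+1}$. By \eqref{eq:max}, $\|\diam D_n\|_q\leq C\sum_{j\leq n}e^{-4\beta j}b_{n-j}$, and the lemma follows.
\end{proof}

\subsection{Towers}

We need a notion of solution covering both the iterates and their limits. A family of random metrics is \emph{tight} in $\cM$ if, for each $p>0$, there are nondecreasing functions $\phi,\psi:(0,1]\to(0,\infty)$ with $\psi(0^+)=0$ such that each member $d$ satisfies, with probability at least $1-p$,
$$\forall x\neq y,\qquad\phi(|x-y|)\leq d(x,y)\leq\psi(|x-y|).$$
Such a family is relatively compact in law in $\cM$.

\begin{defi}\label{def:tower}
A \emph{tower} of height $H\leq\infty$ is a family $d=(d_Q)$ of random geodesic metrics $d_Q\in\cM$, indexed by the cubes of level at most $H$, such that:
\begin{enumerate}[$(i)$]
\item $d_Q=\Glue(W_Pd_P: P\text{ child of }Q)$ if the level of $Q$ is less than $H$;
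\item for each $k$, the \emph{subtowers} $\big((d_P)_{P\subseteq Q},(W_P)_{P\subsetneq Q}\big)$, $Q\in\cQ_k$, are i.i.d.\ and independent of $\cF_k$.
\end{enumerate}
Its \emph{root} is $D:=d_I$. Two towers with the same weights and height form a \emph{pair} if $(ii)$ holds for them jointly.

A tower is \emph{tight} with scales $(s_k)$ if $s_0=1$, $C_0^{-1}\leq s_{k+1}/s_k\leq C_0$, and the metrics $d_Q/s_k$, for $Q\in\cQ_k$ and all $k$, are tight in $\cM$. It is \emph{regular} if in addition
$$\|\diam d_Q\|_q\leq C_0s_k\quad\text{for }Q\in\cQ_k,\qquad s_{k+j}\leq C_0e^{\beta j}s_k .$$
\end{defi}

An estimate is called \emph{uniform} if it depends on the towers only through $C_0$ and the functions $\phi,\psi$. A subtower of level $k$ of a regular tower, divided by $s_k$, is regular with the same constants. Gluing being associative, we have $D=\Glue(w(Q)d_Q:Q\in\cQ_k)$ for all $k\leq H$. In a regular tower, \eqref{eq:max} gives
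\begin{equation}\label{eq:Delta}
\|\Delta_k\|_q\leq Ce^{-3\beta k},\qquad\text{where }\ \Delta_k:=\max_{Q\in\cQ_k}w(Q)\diam d_Q .
\end{equation}

\subsection{Basic properties of gluing}

Consider a tower and a level $k$. A path lies at positive $D$-distance from the cubes of $\cQ_k$ that it does not meet. Hence these cubes are not used by nearly optimal sequences joining close points of the path. It follows that \emph{the length of a path can be computed in the gluing of the cubes that it meets}. We call this property \emph{locality}. In particular, the length of a path in the interior of $Q$ is $w(Q)$ times its $d_Q$-length.

Set $\eta:=4^{-2^N-2}$. A family $\cC\subset\cQ_k$ is \emph{$\kappa$-resistant} if each path of diameter at least $\eta2^{-k}$ which meets no cube of $\cQ_k\setminus\cC$ has length at least
$$\kappa\,\min\{w(Q):Q\in\cQ_k\text{ meets the path}\}.$$
For a vertex $z$ of level $k$, glue the metrics $d_Q$, without weights, over the cubes $Q\in\cC$ containing $z$. Let $\kappa(\cC)$ be the least distance, in any of these gluings, between two points with $|x-y|\geq\eta2^{-k}$. This number depends only on $(d_Q)_{Q\in\cC}$. The cubes met by a path of diameter less than $2^{-k}$ share a vertex. So, by locality, $\cC$ is $\kappa(\cC)$-resistant.

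In a tight tower, for every $M$,
\begin{equation}\label{eq:kappa}
\lim_{t\to0}\P\big(\kappa(\cC)\leq ts_k\big)=0\quad\text{uniformly in $k\geq1$ and $\cC\subset\cQ_k$ with }\#\cC\leq M.
\end{equation}
Indeed, removing cubes increases distances, so it is enough to consider $2^N$ cubes around a vertex. These have the same joint law as the children $P$ of a cube $Q$. And $d_Q$ is at most $\max_PW_P$ times the unweighted gluing of the $d_P$.

\begin{lem}\label{lem:resist}
\begin{enumerate}[$(i)$]
\item If $\cQ_k$ is $\kappa$-resistant and $Q_x,Q_y\in\cQ_k$ contain $x,y$ respectively, then
$$\Lambda_k(x,y)\leq\kappa^{-1}D(x,y)+w(Q_x)+w(Q_y).$$
\item Let $\cC\subset\cQ_k$ be $\kappa$-resistant. Let $\gamma$ be a path parametrized by length, of diameter $2^{-k}/8$, which meets no cube of $\cQ_k\setminus\cC$. Then there are $Q\in\cC$ and times $s<t$ such that
$$\gamma(s),\gamma(t)\in Q,\qquad t-s\geq\kappa\, w(Q).$$
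\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Cut a geodesic into consecutive pieces of diameter $2^{-k}/8$, the last one being possibly smaller. For each full piece, take the lightest cube that it meets. Together with $Q_x$ and $Q_y$, these cubes form a chain with the required weight.

$(ii)$ We prove by induction on $j\geq1$ that the conclusion holds for paths of diameter at least $4^j\eta2^{-k}$ meeting at most $j$ cubes, all in $\cC$. The case $j=2^N$ gives the lemma. Let $Q$ be the lightest cube met, and let $s,t$ be the first and last visits to $Q$. If $\gamma[s,t]$ has diameter at least $\eta2^{-k}$, which is the case when $j=1$, we conclude by resistance. Otherwise one of the two remaining parts has diameter larger than $4^{j-1}\eta2^{-k}$. After a slight shortening it avoids $Q$, and the induction hypothesis applies.
\end{proof}

For the tower $d_Q=D^Q_{n-k}$ of height $n$, the number $\kappa(\cQ_n)$ is bounded below by a positive constant. Since $\E W<1\leq a_n$, part $(i)$ gives
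\begin{equation}\label{eq:nonzero}
\E\diam D_n\geq c\,a_n\quad\text{for large }n.
\end{equation}

\section{Capturing the iteration}\label{sec:capture}

The purpose of this section is to show that the metrics $D_n/a_n$ are the roots of uniformly regular towers. A change of norm affects $D_n$ by a bounded factor, so we assume here that $\|\cdot\|=|\cdot|$. The law of $D_n$ is then invariant under the symmetries of the cube.

\subsection{Choosing the moments}

In the frame moving with the candidate speed, the position of the iteration is $\log a_n=o(n)$, and it might oscillate. In a frame which is slower by $\eps>0$, the position $\log a_n+\eps n$ tends to $+\infty$. We capture the sequence when this position is at a record, that is, along the infinite set
$$\cR_\eps:=\{n:\ a_{n-j}\leq e^{\eps j}a_n\ \text{ for all }0\leq j\leq n\}.$$
Let $D_n^*$ be the metric on $[0,2]^N$ obtained by gluing $2^N$ independent copies of $D_n$ without weights.

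\begin{prop}\label{prop:tight}
Let $\mathcal N$ be a set of integers such that $a_{n-j}\leq Ce^{2\beta j}a_n$ for all $n\in\mathcal N$ and $0\leq j\leq n$, with a fixed $C$. Then the metrics $D_n/a_n$, $n\in\mathcal N$, are tight in $\cM$ and their diameters are bounded in $L^q$. Moreover, for every $\rho>0$,
\begin{equation}\label{eq:star}
\lim_{t\to0}\ \sup_{n\in\mathcal N}\P\Big(\min_{|x-y|\geq\rho}D_n^*(x,y)\leq ta_n\Big)=0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: compactness.}
For $n\in\mathcal N$ and $k\leq n$, Lemma~\ref{lem:moment} and \eqref{eq:max} give
\begin{equation}\label{eq:holder}
\|\diam D_{n-k}\|_q\leq Ce^{2\beta k}a_n,\qquad
\Big\|\max_{Q\in\cQ_k}w(Q)\diam D^Q_{n-k}\Big\|_q\leq Ce^{-2\beta k}a_n .
\end{equation}
So the functions $D_n/a_n$ are tight in $C(I\times I)$. As $D_n\geq D_n^*$ on $I$, it only remains to prove \eqref{eq:star}.

Suppose that it fails. Then there are $\rho,p>0$, a sequence $n\to\infty$ in $\mathcal N$ and $t_n\to0$ such that the probability in \eqref{eq:star}, with $t=t_n$, is at least $p$. We may assume that $D_n/a_n$ converges in law to a continuous pseudo-metric $D_\infty$. By \eqref{eq:nonzero} and uniform integrability, $D_\infty$ is not almost surely zero.

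\smallskip
\emph{Step 2: a zero-one law.}
Fix $j$ with $2^{-j}\leq\rho$, and $h>j+2$. Extend the independent family $D^Q_{n-h}$ to all dyadic cubes $Q\subset\R^N$ of side $2^{-h}$. Let $P$ be such a cube, and let $u\in2^{-h}\Z^N$ satisfy $2^{-j-1}\leq|u|\leq2^{-j+1}$. Glue the metrics $D^Q_{n-h}/a_n$, without weights, over the cubes with $\dist(Q,P)\leq2^{-j+2}$. Let $L_n(P,u)$ be the resulting distance between $P$ and $P+u$. Its law does not depend on $P$, and it is bounded in $L^q$.

On the event in \eqref{eq:star}, follow a geodesic from $x$ to $y$ until it first reaches distance $2^{-j}$ from $x$. By locality, some $L_n(P,u)$ with $P\subset[0,2]^N$ is at most $t_n$ divided by the smallest weight $w$ of level $h$ in $[0,2]^N$. There are finitely many choices of $(P,u)$. Hence there is $u=u_{j,h}$ such that, along a subsequence, $L_n:=L_n(P,u)$ converges in law to a variable $L$ with $\P(L=0)>0$.

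We claim that $L=0$ almost surely. View $L_n$ as a locally Lipschitz function of the variables $\log W_Q$ of levels $k\in(h,n]$, and let $t_Q\geq0$ be its partial derivatives. By homogeneity, the $t_Q$ of a given level add up to $L_n$. Also, $t_Q$ is at most the diameter of the weighted piece carried by $Q$. Indeed, a nearly optimal sequence cannot spend much more than this in $Q$, since its part between the first and last uses of $Q$ could be replaced by a single step. By \eqref{eq:max} and \eqref{eq:holder}, the largest such diameter $\tilde\Delta_k$ at level $k$ has expectation at most $Ce^{-2\beta k}$, where $C$ depends on $j,h$ but not on $n$. The Poincar\'e inequality now gives, for $0<t<1/2$,
$$\Var\log(L_n+t)\leq C\,\E\sum_Q\frac{t_Q^2}{(L_n+t)^2}\leq C\sum_k\E\min\{1,\tilde\Delta_k/t\}\leq C\log\frac1t .$$
Writing the variance with two independent copies and using Fatou's lemma, we find
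$$\P(L=0)\,\E\log^2(1+L/t)\leq C\log(1/t).$$
Letting $t\to0$ proves the claim.

\smallskip
\emph{Step 3: there is no intermediate state.}
If $P\in\cQ_h$ is at distance at least $2^{-j+3}$ from $\partial I$, then $D_n(P,P+u)/a_n\leq L_n(P,u)\max_{Q\in\cQ_h}w(Q)$. Thus $D_\infty(P,P+u_{j,h})=0$ almost surely, for all such $P$. Let $u_j$ be a limit point of $u_{j,h}$ as $h\to\infty$. By continuity, $D_\infty(x,x+u_j)=0$ whenever $\dist(x,\partial I)>2^{-j+3}$.

Let $u$ be a limit point of $u_j/|u_j|$. Adding up steps $u_j$ and letting $j\to\infty$, we see that $D_\infty$ vanishes almost surely along all segments parallel to $u$ in the interior of $I$. The vector $u$ is deterministic. So the same holds for its images under the symmetries of the cube, and these span $\R^N$. Hence $D_\infty\equiv0$ almost surely, contradicting Step~1.
\end{proof}

\subsection{From the good moments to all moments}

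\begin{prop}\label{prop:gaps}
For every $\eps\in(0,\beta]$, the set $\cR_\eps$ has bounded gaps.
\end{prop}

\begin{proof}
Let $k$ be large, $r:=\lceil\sqrt k\,\rceil$, and $n\in\cR_\eps$ with $n\geq r$. We show that $a_{n+k}>e^{-\eps k}a_n$ if $k$ is large enough, independently of $n$. This implies that $\cR_\eps$ meets $(n,n+k]$.

The sequence $g_i:=\log a_i+2\eps i$ has increments at most $A:=\log a_1+2\eps$. Therefore
$$g_n-Aj\leq g_{n-j}\leq g_n-\eps j\qquad\text{for }0\leq j\leq n.$$
So the maximum of $g$ over $[0,n-r]$ is attained at a point $n-r'$ with $r\leq r'\leq Ar/\eps$. We have $n-r'\in\cR_{2\eps}\subset\cR_{2\beta}$ and $a_{n-r'}\geq a_1^{-r'}a_n$.

Set $h:=k+r'$, and regard $D_{n+k}$ as a gluing of copies of $D_{n-r'}$ at level $h$. Call a vertex of level $h$ \emph{weak} if the family $\cC$ of cubes containing it has $\kappa(\cC)<c\,a_{n-r'}$. By \eqref{eq:star}, we can fix $c>0$ so that each vertex is weak with probability at most $p$, where $3^Np^{2^{-N}}\leq1/2$. Vertices in the same parity class are weak independently.

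Consider a path of diameter at least $\eta2^{-k}$. The vertices within distance $2^{-h-1}$ of it contain a self-avoiding sequence of $l:=\lfloor\eta2^{r'}\rfloor$ vertices, consecutive ones being at distance $2^{-h}$. The probability that some such sequence consists only of weak vertices is at most $(2^h+1)^N2^{-l}$, which is less than $e^{-k}$ for large $k$. Next, the probability that $w(P)<e^{-\eps k/2}w(Q)$ for some $P\in\cQ_h$ and $Q\in\cQ_k$ with $P\subset Q$ is at most
$$2^{Nh}(\E W^{-s})^{r'}e^{-s\eps k/2}.$$
This is also less than $e^{-k}$, if $s$ is fixed large enough and $k$ is large.

Outside these two events, every such path has a subpath of diameter $\eta2^{-h}$ which meets only the cubes around a vertex that is not weak. Hence $\cQ_k$ is $\kappa$-resistant with $\kappa=c\,a_1^{-r'}e^{-\eps k/2}a_n$. We take expectations in Lemma~\ref{lem:resist}$(i)$. On the exceptional events we use H\"older's inequality and $b_k=e^{o(k)}$. As $k\to\infty$, we obtain
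$$1\leq a_k\leq o(1)+Ca_1^{Ar/\eps}e^{\eps k/2}\,\frac{a_{n+k}}{a_n},$$
which gives the desired inequality.
\end{proof}

Comparing any $n$ with the next element of $\cR_\eps$ and using submultiplicativity, we deduce that
\begin{equation}\label{eq:slow}
\forall\eps>0,\ \exists C_\eps,\ \forall\, 0\leq j\leq n,\qquad a_j^{-1}\leq a_{n-j}/a_n\leq C_\eps e^{\eps j}.
\end{equation}
Thus Proposition~\ref{prop:tight} applies to the set of all integers. In other words,
\begin{equation}\label{eq:finite}
d_Q:=D^Q_{n-k}/a_n\quad(Q\in\cQ_k),\qquad s_k:=a_{n-k}/a_n
\end{equation}
defines a regular tower of height $n$, with constants independent of $n$.

\section{Comparison of two towers}\label{sec:compare}

In this section $(d,d')$ is a pair of towers with roots $D,D'$. We assume that $d$ is tight with scales $(s_k)$ and that $d'$ is regular with scales $(s'_k)$. Lengths and resistance refer to $d$, and $\Delta'_k$ refers to $d'$.

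For $R\in\cQ_k$, let $\cB(R)$ be the family of cubes of level $k$ touching $R$. Given $K$, we say that $R$ is \emph{sound} if $\cB(R)$ is $(s_k/K)$-resistant and $\diam d'_P\leq Ks'_k$ for all $P\in\cB(R)$.

\begin{lem}\label{lem:sound}
There are uniform constants $K,M$ such that, if the height is at least $Mk_0$, then every point of $I$ lies in a sound cube of level in $[k_0,Mk_0]$, with probability tending uniformly to $1$ as $k_0\to\infty$.
\end{lem}

\begin{proof}
Soundness depends on all finer levels, so it is not independent from one level to another. We use a recursion instead. Let $r$ satisfy $2^{-r}\leq\eta/20$, and fix nested cubes $R_k\in\cQ_k$ for $k=k_0,k_0+r,\dots,k_0+Jr$. Let $\cC_k$ consist of the cubes of level $k+r$ which descend from $\cB(R_k)$ and do not belong to $\cB(R_{k+r})$. For $P\in\cQ_{k+r}$, let $\hat w(P)$ be the product of the last $r$ factors in $w(P)$. Set
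$$X_k:=\max_{P\in\cB(R_k)}\frac{\diam d'_P}{s'_k},\qquad
\xi_k:=\frac{s'_{k+r}}{s'_k}\sum_{P\in\cB(R_{k+r})}\hat w(P),\qquad
Y_k:=\sum_{P\in\cC_k}\hat w(P)\frac{\diam d'_P}{s'_k}.$$
The diameter of a gluing is at most the sum of the diameters of its pieces, so $X_k\leq\xi_kX_{k+r}+Y_k$. Moreover, a path of diameter at least $\eta2^{-k}$ has a subpath of diameter $2^{-k-r}$ avoiding the cubes of $\cB(R_{k+r})$. So $\cB(R_k)$ is $\kappa_k$-resistant, with $\kappa_k:=\kappa(\cC_k)\min_{\cC_k}\hat w$.

Let $G_k$ be the event $\{Y_k\leq K/2,\ \kappa_k\geq s_k/K\}$, and put
$$\hat X_k:=\max\{1,X_k/K\},\qquad\zeta_k:=2\xi_k+(1+Y_k/K)\1_{G_k^c}.$$
If $R_k$ is not sound, then $\hat X_k\leq\zeta_k\hat X_{k+r}$. This is clear off $G_k$. On $G_k$ we must have $X_k>K\geq2Y_k$, whence $X_k\leq2\xi_kX_{k+r}$.

Now $\|\xi_k\|_q\leq C2^{-Nr/q}e^{-3\beta r}$. Using \eqref{eq:kappa}, we can take first $r$ and then $K$ so large that $\|\zeta_k\|_q\leq2^{-Nr/q}e^{-\beta r}$. The variable $\zeta_k$ depends only on $\cF_{k+r}$ and on the subtowers of $\cC_k$. The later $\zeta$'s and $\hat X_{k_0+Jr}$ depend only on the subtowers of $\cB(R_{k+r})$. Hence $\zeta_{k_0},\dots,\zeta_{k_0+(J-1)r},\hat X_{k_0+Jr}$ are independent. If no $R_k$ is sound, their product is at least $1$. By Markov's inequality, this has probability at most $C2^{-NrJ}e^{-\beta qrJ}$.

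Summing over the $2^{N(k_0+rJ)}$ nested sequences gives the bound $C2^{Nk_0}e^{-\beta qrJ}$. We conclude by taking for $J$ a large multiple of $k_0$.
\end{proof}

\begin{prop}\label{prop:compare}
On the event of Lemma~\ref{lem:sound}, any two points $x,y$ are joined by a chain of cubes with levels in $[k_0,Mk_0]$ such that
\begin{equation}\label{eq:chain}
\sum_iw(Q_i)\diam d'_{Q_i}\leq K'D(x,y)+2\Delta'_{k_0},\qquad K':=K^2\max_{k_0\leq k\leq Mk_0}\frac{s'_k}{s_k}.
\end{equation}
In particular, for towers of infinite height, $D'\leq K^2\big(\limsup_k s'_k/s_k\big)D$ almost surely.
\end{prop}

\begin{proof}
Let $\gamma$ be a geodesic from $x$ to $y$, parametrized by length. A time is \emph{covered at level $k$} if $\gamma$ is then in a sound cube of level $k$. We prove the following by downward induction on $k\in[k_0,Mk_0+1]$.

\smallskip
\emph{Let $s\leq t$, and let $P\ni\gamma(s)$ and $P'\ni\gamma(t)$ be cubes of level at most $k$. Suppose that no time in $(s,t)$ is covered at a level in $[k_0,k)$. Then there is a chain from $P$ to $P'$ whose intermediate cubes have levels in $[k,Mk_0]$ and satisfy $\sum w(Q)\diam d'_Q\leq K'(t-s)$.}
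\smallskip

For $k=Mk_0+1$ the hypothesis forces $s=t$, and $P$ touches $P'$. Let $k\leq Mk_0$. Cut $\gamma[s,t]$ into consecutive pieces of diameter $2^{-k}/8$, the last one being possibly smaller. Select the full pieces which meet only cubes of $\cB(R)$, for some sound $R\in\cQ_k$. In each of them, Lemma~\ref{lem:resist}$(ii)$ provides a time interval $T_i$ whose endpoints are mapped into a cube $Q_i\in\cQ_k$ with
$$w(Q_i)\diam d'_{Q_i}\leq K'|T_i|.$$
The $T_i$ leave gaps in $[s,t]$, each joining two consecutive cubes of the list $P,Q_1,Q_2,\dots,P'$.

If a gap contains no time covered at level $k$, we fill it using the induction hypothesis. Otherwise, consider the piece containing such a time and its two neighbours. Those which exist and are full have been selected. So the gap lies within three consecutive pieces, and the cubes at its ends are at distance less than $2^{-k}$. They touch, and nothing has to be inserted. The $T_i$ and the gaps do not overlap, so the induction is complete.

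The case $k=k_0$ gives \eqref{eq:chain}. Its left-hand side is at least $D'(x,y)$, and the last statement follows from \eqref{eq:Delta}.
\end{proof}

\section{Rerouting geodesics}\label{sec:reroute}

Let now $(d,d')$ be a pair of regular towers of height $H$, with the same scales and constants. Fix $x,y\in I$. Let $\gamma$ be a $D$-geodesic from $x$ to $y$, parametrized by length and chosen as a measurable function of $D$. Let $\mu(A)$ be the time that $\gamma$ spends in a set $A$.

Let $0<\theta<\theta'$, and denote by $\frac12Q$ the closed cube concentric with $Q$ and of half its side. We measure the shortcuts that $D'$ offers along $\gamma$ by
$$\tau(Q):=\max\big\{t-s:\ \gamma[s,t]\subset\tfrac12Q,\ \ D'(\gamma(s),\gamma(t))\leq\theta'(t-s)\big\},$$
with $\tau(Q):=0$ if $\gamma$ misses $\frac12Q$.

Shortcuts will be detected by a single test. For $\delta\in(0,1/4)$, consider the two segments
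$$J^-:=[0,\tfrac12-\delta]\times\{\tfrac12\}^{N-1},\qquad J^+:=[\tfrac12+\delta,1]\times\{\tfrac12\}^{N-1},$$
and their images $J_S^\pm$ in a cube $S$. Given $r_0$, we call a level $k$ \emph{favourable} for $(d,d',\theta)$ if
\begin{equation}\label{eq:test}
d'_S(J_S^-,J_S^+)\leq\theta\,d_S(J_S^-,J_S^+)
\end{equation}
holds with probability at least $1/2$ for $S\in\cQ_{k+r_0}$.

\begin{prop}\label{prop:reroute}
There are uniform constants $\delta,r_0$ with the following property. For all $0<\theta<\theta'$, there are uniform $C$, $r$ and $\eps_l\to0$, independent of $x,y$, such that
\begin{equation}\label{eq:reroute}
\E\big[\1_E\,\mu(\Pi^l)\big]\leq\frac Cl\sum_{k\in\cG}\ \sum_{\substack{Q\in\cQ_k\\ \dist(Q,\Pi)\leq12\cdot2^{-k}}}\E\big[\1_E\,\tau(Q)\big]+\eps_l .
\end{equation}
Here $6\leq l\leq H-r$, $\cG$ is any set of at least $l/5$ favourable levels in $(l/2,l]$, $E$ is any event of $\cF_{\lfloor l/2\rfloor}$, $\Pi\subset I$ is any closed set, and $\Pi^l:=\{z:\dist(z,\Pi)<2^{-l}\}$.
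\end{prop}

\begin{proof}
For $Q\in\cQ_k$ we set
$$\omega(Q):=s_kw(Q),\qquad g(Q):=D(x,y)-D(x,Q)-D(Q,y).$$
Notice that $g(Q)\geq t-s$ if $\gamma(s),\gamma(t)\in Q$.

\smallskip
\emph{Step 1: protected cubes.}
Let $k\in\cG$. A cube $Q\in\cQ_k$ is \emph{typical} if its subtowers satisfy:
\begin{enumerate}[$(a)$]
\item $\phi(2^k|z-z'|)\leq d_Q(z,z')/s_k\leq\psi(2^k|z-z'|)$ for all $z\neq z'$ in $Q$;
\item some $S\in\cQ_{k+r_0}$ contained in the interior of $\frac12Q$ satisfies \eqref{eq:test};
\item the cubes $P\subset Q$ of level $k+r$ satisfy $K_1^{-1}\leq W_P\leq K_1$ and
$$\sum_P\frac{w(P)}{w(Q)}\big(\diam d_P+\diam d'_P\big)\leq K_1s_k.$$
\end{enumerate}
For $R\in\cQ_k$, let $\cA(R):=\{Q\in\cQ_k:0<\dist(Q,R)\leq10\cdot2^{-k}\}$. We say that $R$ is \emph{protected} if all cubes of $\cA(R)$ are typical, $\kappa(\cA(R))\geq\kappa s_k$, and the last three factors of $w(Q)$ lie in $[K_0^{-1},K_0]$ for all $Q\in\cA(R)\cup\cB(R)$. This event depends only on $\cF_k$ and on the subtowers of $\cA(R)$.

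Fix $p$ with $2^{N+1}p^{1/80}\leq1/2$. We choose the constants so that each $R$ is protected with probability at least $1-p$, in the following order. First we fix $\phi,\psi,r_0,\kappa,K_0$, so that all conditions except $(c)$ hold with probability at least $1-p/2$. This uses \eqref{eq:kappa} and the independence of the tests \eqref{eq:test}, and the choice does not depend on $\delta,\theta,\theta'$. Then $\delta$ and $r$ are fixed in Step~3. Finally $K_1$ is taken large.

Consider nested cubes $R_k$. If $k'\geq k+8$, the protection of $R_{k'}$ depends only on the subtowers of $\cB(R_k)$. So the protection events are independent along a residue class modulo $8$, and one class contains at least $l/40$ levels of $\cG$. The probability that more than half of these fail is at most $2^lp^{l/80}$. Summing over $\cQ_l$, we find that, with probability at least $1-2^{-l}$, every point of $I$ lies in protected cubes of at least $l/80$ levels of $\cG$.

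Call $R\in\cQ_k$ \emph{remote} if $x$ and $y$ are at distance more than $11\cdot2^{-k}$ from it. The time spent by $\gamma$ within distance $12\cdot2^{-l/2}$ of $x$ or $y$ is at most $C\Delta_{\lfloor l/2\rfloor}$. Using \eqref{eq:Delta} and the $L^q$ bound on $D(x,y)$, we obtain
\begin{equation}\label{eq:step1}
\E\big[\1_E\,\mu(\Pi^l)\big]\leq\frac{80}l\sum_{k\in\cG}\ \sum_{\substack{R\in\cQ_k\text{ remote}\\ R\cap\Pi^l\neq\emptyset}}\E\big[\1_E\1_{\{R\text{ protected}\}}\,\mu(R)\big]+\eps_l .
\end{equation}

\smallskip
\emph{Step 2: resampling.}
Call $Q$ \emph{useful} if it is typical, contains neither $x$ nor $y$, and satisfies $g(Q)\geq\kappa\,\omega(Q)$. We claim that, for remote $R\in\cQ_k$,
\begin{equation}\label{eq:step2}
\E\big[\1_E\1_{\{R\text{ protected}\}}\,\mu(R)\big]\leq C\,\E[\1_E\,\Theta],\qquad
\Theta:=\sum_{Q\in\cA(R)}\omega(Q)\1_{\{Q\text{ useful}\}}.
\end{equation}
Replace the subtowers of $\cB(R)$ by independent copies $\bar d$, and let $\bar D$ be the new root. The variable $Z:=\sum_{P\in\cB(R)}\diam\bar d_P/s_k$ is independent of the original towers and has bounded expectation. We show that, if $R$ is protected,
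\begin{equation}\label{eq:resample}
\bar D(x,y)\leq D(x,y)-\mu(R)+C(1+Z)\Theta .
\end{equation}
The variables $\bar D(x,y)$ and $D(x,y)$ have the same expectation on $E\cap\{R\text{ protected}\}$, so this gives \eqref{eq:step2}.

If $\gamma$ meets no cube of $\cB(R)$, then \eqref{eq:resample} follows from locality. Otherwise, apply Lemma~\ref{lem:resist}$(ii)$ to the piece of diameter $2^{-k}/8$ which starts when $\gamma$ first comes to distance $3\cdot2^{-k}$ from $R$. Do the same for the reversed geodesic. We get useful cubes $Q^\pm\in\cA(R)$, at distance at most $3\cdot2^{-k}$ from $R$, and times $t^-<t^+$ with $\gamma(t^\pm)\in Q^\pm$. All visits to $\cB(R)$ occur in $(t^-,t^+)$. In particular $t^+-t^-\geq\mu(R)$, and the two outer parts of $\gamma$ keep their length for $\bar D$.

The cubes $Q^\pm$ are at distance at most $7\cdot2^{-k}$, so their ancestors of level $k-3$ touch. Every cube $P\in\cQ_k$ in one of these ancestors belongs to $\cA(R)\cup\cB(R)$ and satisfies $w(P)\leq K_0^6(w(Q^-)+w(Q^+))$. Travelling through these cubes, we get $\bar D(\gamma(t^-),\gamma(t^+))\leq C(1+Z)\Theta$. This proves \eqref{eq:resample}.

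\smallskip
\emph{Step 3: forcing a shortcut.}
We claim that there are constants $c,\eps>0$ with the following property. If $Q\in\cQ_k$ is useful, there is a family $\mathcal P$ of subcubes of $Q$ of level $k+r$ such that, once $W_P$ is multiplied by $\eps$ for $P\in\mathcal P$ and the levels above are glued again, $\tau(Q)\geq c\,\omega(Q)$ for any choice of the geodesic.

We change units so that $Q$ has side $1$ and $\omega(Q)=1$. Then $D(z,z')\leq\psi(|z-z'|)$ on $Q$. By locality, a path which starts at $z\in Q$ with $\dist(z,\partial Q)\geq\rho$, and reaches distance $\rho$ from $z$, spends a length at least $\phi(\rho/2)$ before meeting $\partial Q$.

Let $z^-,z^+\in\partial Q$ be points of $Q$ which are $D$-nearest to $x,y$ respectively. Since $g(Q)\geq\kappa$,
\begin{equation}\label{eq:ends}
D(z^-,z^+)\geq\kappa,\qquad D(z^-,y)\geq D(Q,y)+\kappa,\qquad D(x,z^+)\geq D(x,Q)+\kappa .
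\end{equation}
Fix $\rho_1\in(0,1/4)$ with $\psi(\rho_1)\leq\kappa/4$. Then $|z^--z^+|>\rho_1$.

Let $S$ be given by $(b)$. We draw two polygonal arcs $\Gamma^\pm$. The arc $\Gamma^\pm$ goes from $z^\pm$ straight towards the centre of $Q$ until it reaches $\frac12Q$. It then runs in $\frac12Q$, outside the interior of $S$, to the outer end of $J_S^\pm$, and it finishes with $J_S^\pm$. As $N\geq2$, the two middle parts can be taken disjoint. The possible pairs $(z^-,z^+)$ lie in a compact set of pairs of distinct points, and there are finitely many $S$. So we can arrange that any two points $z\in\Gamma^-$, $z'\in\Gamma^+$ satisfy $|z-z'|\geq\rho_2$ unless $(z,z')\in J_S^-\times J_S^+$. Here $0<\rho_2\leq\min\{\rho_1,2^{-r_0-2}\}$ depends only on $N,\rho_1,r_0$, and not on $\delta$.

Each point of $\Gamma^\pm$ is either within $\rho_1$ of $z^\pm$ or at distance at least $\rho_1$ from $\partial Q$. With $c_1:=\min\{\kappa/2,\phi(\rho_2/2)\}$, we deduce from \eqref{eq:ends} that
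\begin{equation}\label{eq:half}
D(\Gamma^-,y)\geq D(Q,y)+c_1,\qquad D(x,\Gamma^+)\geq D(x,Q)+c_1 .
\end{equation}
Furthermore,
\begin{equation}\label{eq:gap}
\text{a path from $\Gamma^-$ to $\Gamma^+$ of length less than $c_1$ joins $J_S^-$ to $J_S^+$ in the interior of $S$.}
\end{equation}
Indeed, if its ends are within $\rho_1$ of $z^-$ and $z^+$, its length is at least $\kappa/2$. So one end is at distance at least $\rho_1$ from $\partial Q$, and the separation of the arcs forces the ends to be in $J_S^-$ and $J_S^+$. If the path met $\partial S$, it would reach distance $2^{-r_0-2}$ from its starting point, and it would again be too long.

We now fix $\delta$ with $\psi(2\delta)\leq c_1/4$. Then $L:=D(\Gamma^-,\Gamma^+)\leq c_1/4$. By \eqref{eq:gap} and locality, $L$ equals $w(S)d_S(J_S^-,J_S^+)$ in the present units. Consequently
$$L\geq c_2:=\phi(2^{1-r_0}\delta),\qquad D'(\Gamma^-,\Gamma^+)\leq\theta L.$$
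Fix $\alpha\in(0,c_2/4]$ such that $\theta t+\alpha\leq\theta'(t-2\alpha)$ for all $t\geq c_2$, and $r>r_0$ with $\psi(2^{-r})\leq\alpha$. This allows us to fix $K_1$, and we take $\eps:=\min\{1,\alpha/K_1\}$.

Let $A^\pm$ be the union of the subcubes of $Q$ of level $k+r$ which meet $\Gamma^\pm$, and let $\mathcal P$ consist of all these cubes. We have $D(A^-,A^+)\geq L-2\alpha>0$. Let $\tilde D\leq D$ and $\tilde D'\leq D'$ be the roots after the modification. They are still geodesic metrics, being gluings bounded below by $\eps D$ and $\eps D'$. By $(c)$, for each of them the diameters of $A^-$ and $A^+$ add up to at most $\alpha$. Hence
$$\tilde D(x,y)\leq D(x,Q)+D(Q,y)+L+\alpha\leq D(x,Q)+D(Q,y)+c_1/2 .$$
Lengths are unchanged outside $A^-\cup A^+$. A path from $x$ to $y$ which misses both sets therefore has length at least $D(x,Q)+D(Q,y)+\kappa$. By \eqref{eq:half}, a path which meets exactly one of them has length at least $D(x,Q)+D(Q,y)+c_1-\alpha$. So every $\tilde D$-geodesic from $x$ to $y$ meets both.

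Such a geodesic has a segment which joins the two sets and avoids them in between. Its length $T$ is the same for $D$ and $\tilde D$, and $L-2\alpha\leq T\leq L+\alpha$. It extends to a path from $\Gamma^-$ to $\Gamma^+$ of $D$-length at most $L+3\alpha<c_1$. By \eqref{eq:gap} it lies in $S\subset\frac12Q$. Its ends are at $\tilde D'$-distance at most $\theta L+\alpha\leq\theta'T$. The claim follows, with $c=c_2/2$.

\smallskip
\emph{Step 4: conclusion.}
The number of possible families $\mathcal P$ is bounded. For each of them, the modification translates a bounded number of variables $\log W_P$, which are independent of the other weights and of the subtowers of level $k+r$. It affects neither $E$ nor $\omega(Q)$. By $(c)$ these variables lie in a fixed compact interval, and their density is continuous and positive. A change of variables therefore gives
$$\E\big[\1_E\,\omega(Q)\1_{\{Q\text{ useful}\}}\big]\leq C\,\E\big[\1_E\,\omega(Q)\1_{\{\tau(Q)\geq c\,\omega(Q)\}}\big]\leq C\,\E\big[\1_E\,\tau(Q)\big].$$
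Each $Q$ belongs to a bounded number of families $\cA(R)$. Together with \eqref{eq:step1} and \eqref{eq:step2}, this yields \eqref{eq:reroute}.
\end{proof}

\section{To the stationary metric}\label{sec:limit}

\subsection{Passing to the limit in the recursion}

From any sequence $n\to\infty$ we can extract a subsequence along which the scales in \eqref{eq:finite} converge, and the towers \eqref{eq:finite} converge in law jointly with the weights. Let $(s_k)$ and $(d_Q)$ be the limits. Gluing is only upper semicontinuous: a path could gain from crossing an interface more and more often. We first rule this out.

\begin{lem}\label{lem:exact}
The limit $(d_Q)$ is a regular tower of infinite height.
\end{lem}

\begin{proof}
The independence properties, the uniform bounds and the existence of midpoints pass to the limit. So only property $(i)$ of Definition~\ref{def:tower} has to be checked. The subtowers being limits of the same kind, it is enough to show that $D=d_I$ coincides with
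$$\hat D:=\Glue(W_Pd_P:P\in\cQ_1).$$

For $P\in\cQ_1$ and $z,z'\in P$, the inequalities
$$W_P\min\{d_P(z,z'),d_P(z,\partial P)\}\leq D(z,z')\leq W_Pd_P(z,z')$$
pass to the limit. So $D\leq\hat D$, and the two metrics agree locally outside $\Pi:=\bigcup_{P\in\cQ_1}\partial P$. The inequality $W_Pd_P\leq w(Q)d_Q$ on $Q\subset P$ also passes to the limit.

Apply Proposition~\ref{prop:compare} to the finite towers, with $d'=d$. The existence, for all $x,y$, of a chain satisfying \eqref{eq:chain} is a closed condition on finitely many weights and metrics. Hence it holds for the limit, with probability tending to $1$ as $k_0\to\infty$. This gives $\hat D\leq K^2D$.

Fix $x,y$, and apply Proposition~\ref{prop:reroute} to the finite towers with $d'=d$, $\theta=1$, $\theta'=2$ and $E$ the whole space. All levels are favourable, and $\tau(Q)\leq\mu(\frac12Q)$. For a cube $Q\in\cQ_k$ appearing in \eqref{eq:reroute}, the points of $\frac12Q$ are at distance between $2^{-k}/4$ and $13\cdot2^{-k}$ from $\Pi$. So these sets have bounded overlap, and
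$$\E\,\mu(\Pi^l)\leq C/l+\eps_l\qquad\text{for all }n\geq l+r.$$
The geodesics, parametrized on $[0,1]$ with constant speed, are tight in $C([0,1],I)$, because the roots are tight in $\cM$. Along a further subsequence they converge, jointly with the towers, to a $D$-geodesic $\gamma$ from $x$ to $y$. Since $\Pi^l$ is open, Fatou's lemma shows that $\gamma$ spends zero time in $\Pi$.

Parametrize $\gamma$ by length. The function $t\mapsto\hat D(x,\gamma(t))$ is $K^2$-Lipschitz, and its derivative is at most $1$ at almost every time. Thus $\hat D(x,y)\leq D(x,y)$ almost surely. We conclude by taking $x,y$ rational.
\end{proof}

\begin{lem}\label{lem:meas}
In a regular tower of infinite height, each $d_Q$ is almost surely a function of the weights strictly below $Q$.
\end{lem}

\begin{proof}
It suffices to treat the root. Let $\cF$ be generated by all the weights, and let $d'$ be a conditionally independent copy of $d$ given $\cF$. Given $\cF$, the subtowers of level $k$ are independent, and the law of each depends only on its own weights. Hence $(d,d')$ is a pair. Proposition~\ref{prop:compare}, applied to the subtowers, gives $d'_Q\leq K^2d_Q$ for all $Q$.

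Fix $x,y$ and $M>0$, and let $U:=\min\{D(x,y),M\}$. Let $U_Q$ be the value of $U$ when $d_Q$ is replaced by $d'_Q$ for a single $Q\in\cQ_k$. Take a minimizing family of sequences in the gluing of level $k$, along which the cost paid in each $Q$ converges to some $t_Q$. As in Proposition~\ref{prop:tight}, $\sum_Qt_Q=D(x,y)$ and $t_Q\leq\Delta_k$. Moreover $(U_Q-U)_+\leq K^2t_Q\1_{\{D(x,y)<M\}}$. The Efron--Stein inequality yields
$$\E\Var(U\mid\cF)\leq\E\sum_{Q\in\cQ_k}(U_Q-U)_+^2\leq K^4M\,\E\Delta_k .$$
By \eqref{eq:Delta} this tends to $0$, so $U$ is $\cF$-measurable.
\end{proof}

\subsection{The sliding argument}

By Lemma~\ref{lem:meas}, any two regular towers of infinite height can be built on the same weights, and they then form a pair.

\begin{prop}\label{prop:slide}
Let $d,d'$ be regular towers of infinite height on the same weights, such that $s'_k/s_k$ is bounded above and away from zero. Then $D'=cD$ almost surely, for a deterministic $c>0$.
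\end{prop}

\begin{proof}
We may use the same scales and constants for both towers. By Proposition~\ref{prop:compare}, there are optimal deterministic constants $0<c_*\leq C_*<\infty$ such that $c_*D\leq D'\leq C_*D$ almost surely. Suppose that $c_*<C_*$, and take $\theta$ strictly between them.

Every level is favourable for $(d,d',\theta)$ or for $(d',d,1/\theta)$. Exchanging the towers replaces $C_*$ with $1/c_*>1/\theta$. So we may assume that, for infinitely many $l$, at least $l/5$ levels in $(l/2,l]$ are favourable for $(d,d',\theta)$.

Fix $\theta'\in(\theta,C_*)$ and $x,y\in I$, and set $F:=C_*D(x,y)-D'(x,y)$. The segments realizing $\tau(Q)$, $Q\in\cQ_k$, are disjoint. Using $D'\leq C_*D$ between them, we get
$$(C_*-\theta')\sum_{Q\in\cQ_k}\tau(Q)\leq F\qquad\text{for all }k.$$
We insert this in \eqref{eq:reroute} with $\Pi=I$, and let $l\to\infty$. This gives
$$\E[\1_ED(x,y)]\leq C\,\E[\1_EF]\qquad\text{for all }E\in\bigcup_j\cF_j,$$
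with $C$ independent of $x,y,E$. Both variables are integrable functions of the weights, so $D(x,y)\leq CF$ almost surely. By continuity, $D'\leq(C_*-1/C)D$ on $I\times I$. This contradicts the optimality of $C_*$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{th:conv}]
Consider a subsequential limit as above. By Lemmas~\ref{lem:exact} and~\ref{lem:meas}, there are measurable maps $f_k$ such that $d_Q=f_k(W^Q)$ for $Q\in\cQ_k$, where $W^Q$ is the family of weights strictly below $Q$. For each $k$, the sequence $(f_{k+j})_{j\geq0}$ defines a regular tower with scales $s_{k+j}/s_k$. Two consecutive such towers satisfy the hypothesis of Proposition~\ref{prop:slide}. Hence $f_{k+1}=c_kf_k$.

Gluing transforms $f_{k+2}$ into $f_{k+1}$ and $f_{k+1}$ into $f_k$, and it commutes with dilations. So $c_k=c$ does not depend on $k$. The tightness of $f_k/s_k$ shows that $c^k/s_k$ is bounded above and away from zero. By \eqref{eq:slow}, $s_k=e^{o(k)}$, and therefore $c=1$. Thus all the $f_k$ equal a single map $f$. It defines a stationary metric with factor $1$, and a regular tower with constant scales.

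By uniform integrability, both $m_n/a_n$ and $m_{n-1}/a_n$ converge along the subsequence to $\E f(W^I)(0,\mathbf e)>0$. Hence $(W^I,D_n/m_n)$ converges in law to $(W^I,D)$, where
$$D:=f(W^I)\big/\,\E f(W^I)(0,\mathbf e).$$
By Proposition~\ref{prop:slide}, this function of the weights depends neither on the subsequence nor on the norm. So the whole sequence converges, and the convergence holds in probability by Lemma~\ref{lem:proba}. We have also shown that $m_{n-1}/m_n\to1$. Returning to the original weights gives the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uniq}]
We keep the normalization $\lambda=1$. Kolmogorov's extension theorem provides copies $D'_Q$ of $D'$ which satisfy $D'_Q=\Glue(\lambda'W_PD'_P:P\text{ child of }Q)$ and the independence property of Definition~\ref{def:tower}. This is the recursive tree process of \cite{AB}. Each $D'_Q$ is continuous and is a gluing over arbitrarily small cubes. So it has approximate midpoints, and it is geodesic. Thus $d_Q:=(\lambda')^kD'_Q$, $Q\in\cQ_k$, is a tight tower with scales $(\lambda')^k$.

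If $\lambda'<1$, an optimal chain for $\Lambda_k$ gives $\E D'(x,y)\leq a_k(\lambda')^k\,\E\diam D'\to0$, which is absurd. If $\lambda'>1$, we apply Proposition~\ref{prop:compare} with the tower of Theorem~\ref{th:conv} in the role of $d'$. It shows that the metric of Theorem~\ref{th:conv} vanishes, which is absurd too. So $\lambda'=1$. The tower $d$ is then regular, and Proposition~\ref{prop:slide} concludes the proof.
\end{proof}

\section{Log-normal weights}\label{sec:lognormal}

We return to the original weights, with $\E W^s=e^{s^2\sigma^2/2}$.

\begin{proof}[Proof of Proposition~\ref{prop:lognormal}]
By the Hammersley--Kingman--Biggins theorem, the largest and smallest values of $w$ on $\cQ_n$ are $e^{(\pm v+o(1))n}$.

$(i)$ Take $q=\sqrt{2N\log2}/\sigma>1$. Then $2^N\E(\lambda W)^q=e^{q(\log\lambda+v)}<1$. Next, a chain of level $n$ from $0$ to $\mathbf e$ has at least $2^n$ cubes, so $1/\lambda\geq2e^{-v}$. Hence $\log\lambda+v\leq2v-\log2$, which is negative when $\sigma^2<(\log2)/(8N)$.

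$(ii)$ Leaving the centre of the heaviest cube shows that $\diam D_n\geq e^{(v+o(1))n}$. If $\log\lambda+v>0$, this is exponentially larger than $m_n\leq Ca_n$. If $\sigma^2\geq2N\log2$, take $s=\sqrt{2\log2}/\sigma<1$. The cubes along the diagonal give
$$\E D_n(0,\mathbf e)^s\leq C2^n(\E W^s)^n=Ce^{snv/\sqrt N}.$$
In both cases $\diam D_n/D_n(0,\mathbf e)\to\infty$ in probability. This ratio is invariant under dilations and continuous on $\cM$, which excludes convergence in law.
\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{theo}{0}
\section*{Appendix}

We state here the classical results used above. The variables $X_i$ are independent.
\begin{enumerate}[$(a)$]
\item \emph{Rosenthal's inequality} \cite{Ros}. If $X_i\geq0$ and $q\geq1$, then
$$\E\Big(\sum X_i\Big)^q\leq C_q\Big[\Big(\sum\E X_i\Big)^q+\sum\E X_i^q\Big].$$
\item \emph{The Efron--Stein inequality} \cite{BLM}. Let $U=f(X_1,\dots,X_n)$ be square integrable, and let $U_i$ be obtained by replacing $X_i$ with an independent copy. Then $\Var U\leq\sum_i\E(U_i-U)_+^2$.
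\item \emph{Tensorization} \cite{BLM}. If each $X_i$ is real and satisfies a Poincar\'e inequality with constant $C$, then $\Var f(X)\leq C\sum_i\E(\partial_if(X))^2$ for Lipschitz functions $f$.
\item \emph{The Hammersley--Kingman--Biggins theorem} \cite{Big}. For a branching random walk with $b$ children and independent centred Gaussian steps of variance $\sigma^2$, the maximum at generation $n$, divided by $n$, converges almost surely to $\sigma\sqrt{2\log b}$.
\end{enumerate}
We also used the following standard fact.

\begin{lem}\label{lem:proba}
Let $X$ take values in a Polish space and $Y_n$ in a separable Banach space. If $(X,Y_n)$ converges in law to $(X,f(X))$ with $f$ measurable, then $Y_n\to f(X)$ in probability.
\end{lem}

\begin{proof}
Given $\eps>0$, choose a continuous map $g$ with $\E\min\{1,\|f(X)-g(X)\|\}<\eps$. Convergence in law gives $\E\min\{1,\|Y_n-g(X)\|\}<\eps$ for large $n$, and the triangle inequality concludes.
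\end{proof}

\end{document}
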